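\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\mathrm d}

\title[Periodic points and torsion points]
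  {Linear Bounds for Periodic Points on Veech Surfaces and Torsion
  Points on Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nonarithmetic Veech surface of genus \(g\) has at most
\(14(g-1)\) periodic points.  The bound is independent of the Veech
group, and linear growth is optimal.  More generally, a translation
surface that is not a torus cover has fewer than \(16g^3\) periodic
points, which gives explicit bounds in the finite blocking and
illumination problems.  The same method shows that a torsion packet on
a complex curve not defined over \(\overline\Q\) has at most
\(22(g-1)\) points, improving a quadratic bound to the optimal order.
The proofs lift the marked points to a bundle of velocities, where they
become integral curves of a vector field, and count them by a degree
formula.
\end{abstract}

\maketitle

\section{Introduction}

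A \emph{translation surface} is a pair \((X,\omega)\), where \(X\) is a
closed Riemann surface and \(\omega\) is a nonzero holomorphic one-form
on it.  We always assume that the genus \(g\) is at least two.  We write
\(\Sigma\) for the set of zeros of \(\omega\) and \(n\) for their
number, so that \(1\leq n\leq2g-2\).  Points outside \(\Sigma\) are
\emph{regular}.  Near a regular point, the primitives of \(\omega\) are
coordinates that differ by translations, and \(\GL_2^+(\R)\) acts on
translation surfaces through these coordinates.  We call
\((X,\omega)\) a \emph{torus cover} if the periods of \(\omega\) form a
lattice in \(\C\).

Let \(\Aff^+(X,\omega)\) be the group of orientation-preserving
homeomorphisms that are affine in these coordinates.  Their derivatives
form the \emph{Veech group}.  If this group is a lattice in
\(\SL_2(\R)\), then \((X,\omega)\) is a \emph{Veech surface}.  It is
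\emph{arithmetic} if the lattice is commensurable with a conjugate of
\(\SL_2(\Z)\), which happens exactly when the surface is a torus cover
\cite{GJ}.  A \emph{periodic point} of a Veech surface is a regular
point with finite \(\Aff^+(X,\omega)\)-orbit.

For an arbitrary translation surface, let \(\cM\) be the closure of its
\(\GL_2^+(\R)\)-orbit.  A regular point \(y\) is called \emph{periodic}
if the orbit closure of the marked surface \((X,\omega;y)\) has the same
dimension as \(\cM\) \cite{AW}.  This extends the previous definition.
The \emph{rel} \(\rho\) of \(\cM\) is the complex dimension of the space
of deformations in \(\cM\) that fix all absolute periods.  One has
\(0\leq\rho\leq n-1\), and \(\rho=0\) for Veech surfaces.

Gutkin, Hubert and Schmidt proved that a nonarithmetic Veech surface
has finitely many periodic points \cite{GHS}.  M\"oller gave a second
proof and determined these points in genus two \cite{Moller}.
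Shinomiya found an explicit bound, which depends on the signature of the
Veech group as well as on the surface \cite{Shinomiya}.  Eskin, Filip
and Wright obtained finiteness for every surface that is not a torus
cover, by an argument that gives no number \cite{EFW,AW}.  These results
leave open the problem of bounding the number of periodic points
explicitly in terms of the genus alone, and of finding its order of
growth.

For Veech surfaces we answer both questions.

\begin{theorem}\label{thm:veech}
A nonarithmetic Veech surface of genus \(g\) with \(n\) zeros has at
most
\[
  12(g-1)+n\leq14(g-1)
\]
periodic points.  For every \(g\geq2\) there is such a surface with at
least \(6(g-1)\) periodic points.
\end{theorem}

The upper bound is the case \(\rho=0\) of the following statement.

\begin{theorem}\label{thm:general}
Let \((X,\omega)\) be a translation surface of genus \(g\) with \(n\)
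zeros that is not a torus cover, and let \(\rho\) be the rel of its
orbit closure.  The number of periodic points is at most
\[
  (\rho+2)(\rho+3)(2g-2+n)-(2\rho+5)n.
\]
In particular, it is less than \(16g^3\).
\end{theorem}

M\"oller showed that periodic points are torsion points in a factor of
the Jacobian.  Our method also applies to torsion points when there is
no flat structure.  A \emph{torsion packet} on \(X\) is a maximal set of
points whose pairwise differences are torsion in the Jacobian.

\begin{theorem}\label{thm:torsion}
Let \(X\) be a smooth projective complex curve of genus \(g\geq2\) that
cannot be defined over \(\overline\Q\).  Every torsion packet on \(X\)
has at most \(22(g-1)\) points.
\end{theorem}

This covers all nonisotrivial curves over function fields of
characteristic zero.  The \(2g+2\) Weierstrass points of a hyperelliptic
curve show that the order of growth is again optimal.

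\begin{remark}
Torsion packets are finite by Raynaud's theorem \cite{Raynaud}, and
their size is bounded in terms of \(g\) by work of K\"uhne
\cite{Kuhne}.  In the setting of Theorem~\ref{thm:torsion}, the best
earlier bound known to us is \(16g^2+32g+124\), due to Looper, Silberman
and Wilms \cite{LSW}; their theorem also holds in positive
characteristic.  It applies to periodic points when the relevant factor
is the whole Jacobian.  The differential equations that we use go back
to Manin \cite{Manin}, and the bundle of velocities to Grauert
\cite{Grauert}.  Buium combined the two with B\'ezout's theorem to
obtain explicit bounds that are at least exponential in \(g\)
\cite{Buium1,Buium2}.  Our Proposition~\ref{prop:count} is a relative of
the tangency formula for foliations \cite{Brunella}.  We do not claim
that our constants are sharp, or that cubic growth occurs in
Theorem~\ref{thm:general}.
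\end{remark}

The proof loosely resembles an argument of Su and Zhong \cite{SZ}.  To
restrict the symmetries of a surface of genus two, they transfer them to
an auxiliary cover or quotient on which the marked data are kept,
determine their local behavior at the zeros, and then bound the number
of fixed points by a global degree formula.  At one step they need to
know the periodic points of the quotient
\cite[Proposition~5.6]{SZ}, and there they rely on M\"oller's result in
genus two.

A Veech group may contain no
elliptic element to work with.  We use the vector field
that generates the Teichm\"uller disk.  We first pass to a cover
branched over the periodic points, which makes Filip's theorem on
relative periods available.  This gives a polynomial equation
\(\Psi=0\) for the velocity with which a periodic point moves along the
disk.  For a Veech surface the equation has degree at most two, so it
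defines at most a double cover of \(X\), and the vector field is tangent
to this cover along every periodic point.  A local computation shows
that it cannot be tangent to a whole component.  The tangencies are
therefore the zeros of a section of a line bundle on \(X\), whose degree
is linear in \(g\).

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} recalls the structure of orbit closures and
introduces velocities.  Section~\ref{sec:covers} treats marked points by
means of branched covers.  Section~\ref{sec:count} contains the degree
count.  Theorems~\ref{thm:veech} and~\ref{thm:general} are proved in
Section~\ref{sec:periodic}, together with applications to quadratic
differentials and to illumination.  Section~\ref{sec:torsion} proves
Theorem~\ref{thm:torsion}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Orbit closures and their Galois conjugates}

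We identify the cohomology groups of the surfaces in a
\(\GL_2^+(\R)\)-orbit through the affine maps between them.  Let
\(p:H^1(X,\Sigma;\C)\to H^1(X;\C)\) be the natural projection.  A field
automorphism \(\sigma\) of \(\C\) acts on both spaces through the
coefficients, and we write \(T^\sigma\) for the image of a subspace
\(T\).

\begin{theorem}\label{thm:known}
Let \(\cM\) be the orbit closure of \((X,\omega)\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set \(\cM\) is an algebraic variety.  In period coordinates it
is given by a linear subspace \(T\subseteq H^1(X,\Sigma;\C)\), which
contains \([\omega]\) and \([\bar\omega]\).  One has \(\dim p(T)=2r\)
and \(\dim T=2r+\rho\) for an integer \(r\geq1\).
\item For each \(\sigma\), the space \(p(T^\sigma)\) either equals
\(p(T)\) or meets it trivially.  It is a subvariation of Hodge
structure.  In particular, the holomorphic forms with class in
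\(p(T^\sigma)\) form a holomorphic bundle of rank \(r\).
\item At every point of the orbit, a holomorphic form whose absolute
class lies in \(p(T^\sigma)\) has its relative class in \(T^\sigma\).
\end{enumerate}
\end{theorem}

Linearity is due to Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, and
the first assertion of (ii) to Wright \cite{Wright}.  The Hodge
structure in (ii) is constructed in \cite{Filip1}.  Part (iii) says that
\(T^\sigma\) is a mixed Hodge substructure; it is Filip's splitting
theorem, from which he deduces algebraicity \cite{Filip2}.  For Veech
surfaces, (ii) and (iii) are due to M\"oller \cite{MollerVHS,Moller}.

\subsection{Families and velocities}\label{sub:velocity}

A \emph{family} is a proper holomorphic submersion \(\cX\to\Delta\) onto
a disk with coordinate \(t\), whose fibers \(X_t\) are connected of
genus \(g\).  To \emph{shrink} is to replace \(\Delta\) by a nonempty
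open subdisk, with any center.  After shrinking, any finite collection
of curves in \(\cX\) becomes a union of pairwise disjoint sections.  We
write \(K\) for the relative canonical bundle.

Let \(\Sigma\subset\cX\) be a union of \(n\geq0\) disjoint sections, and
put
\[
  \chi=2g-2+n.
\]
A chart \((x,t)\) is \emph{adapted} if it misses \(\Sigma\) or meets it
in \(\{x=0\}\).  In the two cases we set, respectively,
\[
  \theta=\partial_x,\quad v=\dot x,
  \qquad\text{and}\qquad
  \theta=x\partial_x,\quad v=\dot x/x.
\]
We call \(v\) the \emph{velocity} of a local section \(x(t)\).  A change
of adapted chart replaces \(v\) by \(ev+f\), where \(e\) and \(f\) are
holomorphic and \(e\) is the transition function of
\(K(\Sigma)^{-1}\).  The velocities therefore form an affine line bundle
\(J\to\cX\), and every section disjoint from \(\Sigma\) lifts to \(J\).

A \emph{second-order field} over a chart is a vector field
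\begin{equation}\label{eq:field}
  D=\partial_t+v\theta+a(x,t,v)\,\partial_v,
\end{equation}
where \(a\) is a polynomial of degree at most two in \(v\) with
holomorphic coefficients.  It acts on polynomials in \(v\) and raises
their degree by at most one.  The lift of a section is an integral curve
of \(D\) exactly when \(\dot v=a\).

A \emph{monic polynomial} of degree \(k\) on \(J\) consists of a monic
polynomial \(G(v)\) with meromorphic coefficients in each chart, such
that a change of chart multiplies \(G\) by \(e^k\).  The mean of its
roots then transforms in the same way as \(v\).  Divisibility is always
understood over the field of meromorphic functions.  We call \(G\)
\emph{invariant} under \(D\) if \(k\geq1\) and \(G\) divides \(DG\).

\section{Branched covers and marked points}\label{sec:covers}

This section shows that, along a Teichm\"uller disk, the integrals of
certain holomorphic forms up to the periodic points stay in a space
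whose dimension does not depend on the number of those points.

\subsection{Lifting the marked points}

For a finite set \(S\) of regular points, let
\(T_S\subseteq H^1(X,\Sigma\cup S;\C)\) be the tangent space to the
orbit closure of \((X,\omega;S)\).  Forgetting some of the marked points
induces a surjection of tangent spaces \cite{AW}.  In particular,
\(T_S\) and \(T\) have the same image in absolute cohomology.

\begin{lemma}\label{lem:lift}
Theorem~\ref{thm:known}\textup{(iii)} holds with \(T_S\) in place of
\(T\).  If all points of \(S\) are periodic, then
\(\dim T_S=2r+\rho\).
\end{lemma}

\begin{proof}
We may assume that \(S\neq\varnothing\), so that
\(X^\circ=X\setminus(\Sigma\cup S)\) has at least two punctures.  Let
\(\pi:Y\to X\) be the branched cover defined by the kernel of
\[
  \pi_1(X^\circ)\longrightarrow H_1(X^\circ;\Z/2\Z).
\]
A loop around any puncture has nonzero image.  Hence the zero set of
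\(\pi^*\omega\) is \(\pi^{-1}(\Sigma\cup S)\).

The kernel is characteristic.  As in \cite[Lemma~3.1]{SZ}, affine maps
that preserve the marked set therefore lift with the same derivative,
and the construction commutes with \(\GL_2^+(\R)\).  It defines a map
from the marked stratum to a stratum without marked points.  This map is
proper, because it preserves the length of the shortest saddle
connection and multiplies area by a constant.  In period coordinates it
is the linear map \(\pi^*\).  Thus the orbit closure of
\((Y,\pi^*\omega)\) has tangent space \(\pi^*T_S\).  Since \(\pi^*\) is
injective, is defined over \(\Q\), and preserves holomorphic forms, the
first assertion follows from Theorem~\ref{thm:known} for \(Y\).

Now let the points of \(S\) be periodic, and let \(\xi\in T_S\) map to
zero in \(T\).  For \(y\in S\), the surjection \(T_{\{y\}}\to T\) is an
isomorphism.  Hence \(\xi\) vanishes on all paths from \(\Sigma\) to
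\(y\).  This holds for every \(y\), so \(\xi=0\).
\end{proof}

\subsection{The Teichm\"uller disk}\label{sub:disk}

For \(|t|<1\), let \(X_t\) be the surface \(X\) with the complex
structure for which
\[
  \omega_t=\omega+t\bar\omega
\]
is holomorphic.  These surfaces lie in the orbit of \((X,\omega)\) and
form a family \(\cX\).  If \(z_0\) is a local primitive of \(\omega\) at
a regular point, then \(z=z_0+t\bar z_0\) and \(t\) are holomorphic
coordinates on \(\cX\).  At a zero of order \(m\), we take the primitive
that vanishes there and use the coordinate \(w\) with \(z=w^{m+1}\).
Each point of \(X\) defines a holomorphic section of \(\cX\).

\begin{proposition}\label{prop:relation}
Suppose that \((X,\omega)\) is not a torus cover, and let \(S\) be a
finite set of periodic points.  After shrinking, there are holomorphic
families of holomorphic one-forms
\(\alpha_0=\omega_t,\alpha_1,\ldots,\alpha_s\), linearly independent on
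each fiber, and a relation
\begin{equation}\label{eq:relation}
  \sum_{i=0}^s\sum_{j=0}^N c_{ij}(t)\,\partial_t^j[\alpha_i]=0
  \qquad\text{in }H^1(X,\Sigma\cup S;\C)
\end{equation}
with holomorphic coefficients.  Here \(1\leq N\leq\rho+2\), the
coefficient \(c_{0j}\) is zero for \(j\geq2\), and \(c_{iN}\) is nonzero
for some \(i\geq1\).
\end{proposition}

\begin{proof}
Suppose first that \(p(T^\sigma)\neq p(T)\) for some \(\sigma\).  Put
\(s=r\), let \(\alpha_1,\ldots,\alpha_s\) be a frame of the holomorphic
forms in \(p(T^\sigma)\), and let
\[
  W=T_S^\sigma+\C[\omega]+\C[\bar\omega].
\]
Otherwise \(p(T)\) is defined over \(\Q\).  Then \(r\geq2\), since for
\(r=1\) the periods of \(\omega\) would form a lattice.  In this case
put \(s=r-1\) and \(W=T_S\), and complete \(\alpha_0\) to a frame of the
holomorphic forms in \(p(T)\).

In both cases \(s\geq1\), and the forms are independent.  By
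Lemma~\ref{lem:lift}, their relative classes lie in the fixed space
\(W\), and \(\dim W\leq2s+\rho+2\).  The functions
\[
  [\omega_t],\qquad \partial_t[\omega_t]=[\bar\omega],\qquad
  \partial_t^j[\alpha_i]\quad(1\leq i\leq s,\ 0\leq j\leq\rho+2)
\]
take values in \(W\), and there are \(2+s(\rho+3)>\dim W\) of them.  So
they satisfy a nontrivial linear relation with holomorphic coefficients.
As the first two are independent, it involves some \(\alpha_i\) with
\(i\geq1\).  Let \(N\) be the highest order to which such a form is
differentiated.

If \(N=0\), then a nonzero holomorphic form on \(X_t\) is cohomologous
to a multiple of \(\bar\omega\).  Its product with \(\omega_t\) is zero,
whereas
\begin{equation}\label{eq:area}
  \int_X\bar\omega\wedge\omega_t=\int_X\bar\omega\wedge\omega\neq0.
\end{equation}
The multiple must be zero, so the form is exact, which is impossible.
\end{proof}

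\section{The degree count}\label{sec:count}

We now work with an arbitrary family and the notation of
Subsection~\ref{sub:velocity}.  We count the sections that satisfy both
a first-order and a second-order equation.

Let \(y\) be a section of \(\cX\).  In a small chart around a point of
\(y\), let \(\cO_y\) be the ring of meromorphic functions with no pole
along \(y\).  It is a discrete valuation ring, and holomorphic vector
fields preserve it.  A polynomial over \(\cO_y\) is \emph{primitive} if
one of its coefficients is a unit.

\subsection{Counting solutions}

Let \(\cL\) be a line bundle on \(\cX\).  Let \(\Psi\) be a holomorphic
section of its pullback to \(J\) that is a polynomial of degree
\(N\geq1\) in \(v\).  The leading coefficient \(\psi\) is a section of
\(\cL\otimes K(\Sigma)^N\), so on a general fiber it has
\[
  d=\deg\cL|_{X_t}+N\chi
\]
zeros.  Suppose that \(\cX\) is covered by adapted charts, each with a
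second-order field \(D\), and that on overlaps two of these fields
differ by a meromorphic multiple of \(\Psi\,\partial_v\).  For a monic
factor \(G\) of \(\Psi\), the class of \(DG\) modulo \(G\) does not
depend on the choice of field.  A \emph{solution} is a section disjoint
from \(\Sigma\) whose lift lies in \(\{\Psi=0\}\) and is an integral
curve of each \(D\).

\begin{proposition}\label{prop:count}
If \(\Psi\) has no invariant monic factor, then the number of solutions
is at most
\[
  \max_{1\leq k\leq N}\bigl((2k+1)d-k^2\chi\bigr).
\]
\end{proposition}

\begin{proof}
It is enough to bound the size of a finite set \(S\) of solutions.

\medskip
\noindent\textit{Step 1: a nonzero meromorphic section.}

Monic greatest common divisors are computed by Euclid's algorithm, so
they are compatible with changes of chart.  Hence the monic squarefree
part \(F\) of \(\Psi\) is a monic polynomial on \(J\).  Let \(k\) be its
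degree, so that \(1\leq k\leq N\).

Put \(G=\gcd(F,DF)\) and \(F=GH\).  Then \(G\) divides
\(DF-G\,DH=H\,DG\), and it is coprime to \(H\).  Thus \(G\) divides
\(DG\), and the hypothesis gives \(G=1\).  If \(v_1,\ldots,v_k\) are the
roots of \(F\), it follows that
\[
  R=\prod_{i=1}^k(DF)(v_i)
\]
is a nonzero meromorphic function in each chart.  A change of chart
multiplies every factor by \(e^k\).  So \(R\) is a meromorphic section
of \(K(\Sigma)^{-k^2}\).  Shrink so that \(S\), the poles of \(F\), and
the divisors of \(R\) and \(\psi\) are supported on disjoint sections.
Summing over all sections \(y\), we have
\begin{equation}\label{eq:degrees}
  \sum_y\ord_yR=-k^2\chi,\qquad \sum_y\ord_y\psi=d.
\end{equation}

\medskip
\noindent\textit{Step 2: the orders of \(R\).}

Let \(b_y\geq0\) be the largest pole order along \(y\) of a coefficient
of \(F\), and let \(\lambda\) be the \(b_y\)-th power of a local
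equation of \(y\).  Then \(\widetilde F=\lambda F\) is primitive, and
\(D\widetilde F\) has coefficients in \(\cO_y\).  Regard them as
polynomials of degrees \(k\) and \(k+1\).  Their resultant is
\[
  \lambda^{k+1}\prod_{i=1}^k(D\widetilde F)(v_i)=\lambda^{2k+1}R,
\]
and it belongs to \(\cO_y\).  Therefore
\begin{equation}\label{eq:ordR}
  \ord_yR\geq-(2k+1)b_y.
\end{equation}

Let \(S_1\) consist of those \(y\in S\) on whose lift \(\widetilde F\)
vanishes identically.  Such a lift is an integral curve of \(D\), so
\(D\widetilde F\) vanishes on it too.  The two polynomials then have a
common root along \(y\), and their resultant vanishes there.  Hence
\eqref{eq:ordR} is strict for \(y\in S_1\).

\medskip
\noindent\textit{Step 3: the orders of \(\psi\).}

Write \(\Psi=\mu\Psi_0\) with \(\mu\in\cO_y\) and \(\Psi_0\) primitive.
By Gauss's lemma, \(\widetilde F\) divides \(\Psi_0\), and \(\Psi_0\)
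divides \(\widetilde F^N\), in the ring \(\cO_y[v]\).  The first
divisibility gives
\begin{equation}\label{eq:ordpsi}
  \ord_y\psi\geq b_y+\ord_y\mu.
\end{equation}
If \(y\in S\setminus S_1\), the second shows that \(\Psi_0\) does not
vanish identically on the lift of \(y\).  Since \(\Psi\) does, we have
\(\ord_y\mu\geq1\).

\medskip
\noindent\textit{Step 4: summation.}

Put \(b=\sum_yb_y\).  From \eqref{eq:degrees}--\eqref{eq:ordpsi} we
obtain
\[
  |S_1|\leq(2k+1)b-k^2\chi,\qquad |S\setminus S_1|\leq d-b.
\]
In particular \(b\leq d\).  Adding the two inequalities gives
\(|S|\leq(2k+1)d-k^2\chi\).
\end{proof}

\subsection{Invariant polynomials have no poles}

The following local statement will be used to verify the hypothesis of
Proposition~\ref{prop:count}.

\begin{lemma}\label{lem:nopole}
In a chart \((x,t)\), let
\[
  E=c(x,t)\,\partial_t+v\,\partial_x+a(x,t,v)\,\partial_v,
\]
where \(c\) is holomorphic and \(a\) is as in \eqref{eq:field}.  Let
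\(G(v)\) be a monic polynomial with meromorphic coefficients that
divides \(EG\).  Then no coefficient of \(G\) has a pole along a
section.
\end{lemma}

\begin{proof}
Let \(y\) be the section \(x=x_0(t)\), let \(k=\deg G\), and choose
\(\lambda=(x-x_0(t))^b\) so that \(\lambda G\) is primitive over
\(\cO_y\).  We have \(E(\lambda G)=C\cdot\lambda G\) for a polynomial
\(C=C_1v+C_0\).  By Gauss's lemma, \(C_1\in\cO_y\).  Let \(a_2\) be the
coefficient of \(v^2\) in \(a\).  Comparing the coefficients of
\(v^{k+1}\) gives
\[
  \partial_x\lambda+ka_2\lambda=C_1\lambda.
\]
Thus \(b/(x-x_0(t))\) lies in \(\cO_y\), and so \(b=0\).
\end{proof}

\section{Periodic points}\label{sec:periodic}

We apply the count to the Teichm\"uller disk of
Subsection~\ref{sub:disk}, with \(\Sigma\) the union of the sections
given by the zeros of \(\omega\).

\subsection{Exclusion of invariant factors}

Write \(\zeta=\dot z\) for the velocity in the coordinate \(z\).
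Replacing \(z_0\) by \(z_0+c\) changes \(z\) to \(z+c+t\bar c\) and
\(\zeta\) to \(\zeta+\bar c\).  Hence the equation \(\ddot z=0\) defines
one vector field
\[
  D=\partial_t+\zeta\,\partial_z
\]
over all regular points.  At a zero of order \(m\), the adapted velocity
\(v=\dot w/w\) satisfies \(\zeta=(m+1)zv\), and
\begin{equation}\label{eq:Dzero}
  D=\partial_t+vw\,\partial_w-(m+1)v^2\partial_v.
\end{equation}
So \(D\) is a second-order field over all of \(\cX\).  A regular point
\(y\in X\) gives the section \(z=z_0(y)+t\bar z_0(y)\), whose lift is an
integral curve of \(D\).

\begin{lemma}\label{lem:noinv}
No monic polynomial on \(J\) is invariant under \(D\).
\end{lemma}

\begin{proof}
Suppose that \(G\) is invariant.  Near every point, including the zeros,
rewrite it as a monic polynomial in \(\zeta\).  Its coefficients are
meromorphic, and it still divides \(DG\).  At a regular point, apply
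Lemma~\ref{lem:nopole} to \(D\).  At a zero of order \(m\), apply it in
the variables \((w,t,\zeta)\) to
\[
  (m+1)w^mD=(m+1)w^m\partial_t+\zeta\,\partial_w.
\]
After shrinking, all the coefficients are therefore holomorphic.

Let \(f\) be the mean of the roots.  It is holomorphic in each chart,
and it changes by \(\bar c\) when \(z_0\) changes by \(c\).  Thus
\(f-\bar z_0\) is a single-valued continuous function on \(X_t\).  It
follows that \(\dd f\) is a holomorphic one-form on \(X_t\) cohomologous
to \(\bar\omega\).  This contradicts \eqref{eq:area}.
\end{proof}

\subsection{The equation for periodic points}

\begin{proposition}\label{prop:psi}
Let \(S\) and \(N\) be as in Proposition~\ref{prop:relation}.  There is
a holomorphic function \(\Psi\) on \(J\), polynomial of degree exactly
\(N\) in the velocity, that vanishes over \(\Sigma\) and on the lift of
every point of \(S\).
\end{proposition}

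\begin{proof}
Fix a zero \(P\), and let \(A_i=\int_P\alpha_i\) be the fiberwise
primitive, a holomorphic function on the universal cover of \(\cX\).
With the coefficients of \eqref{eq:relation}, put
\[
  \Psi=\sum_{i,j}c_{ij}(t)\,D^jA_i.
\]
This is a polynomial of degree at most \(N\) in the velocity, with
holomorphic coefficients.  Continuation along a loop \(\gamma\) adds the
function
\begin{equation}\label{eq:period}
  \sum_{i,j}c_{ij}(t)\,\partial_t^j\int_\gamma\alpha_i,
\end{equation}
which is zero by \eqref{eq:relation}.  Hence \(\Psi\) descends to \(J\).

On the lift of \(y\in S\), the field \(D\) acts as differentiation in
\(t\).  The value of \(\Psi\) there is \eqref{eq:period} for a path
\(\gamma\) from \(P\) to \(y\), so it is zero.  Near a zero \(P'\), the
function \(A_i\) is the sum of \(\int_P^{P'}\alpha_i\) and a multiple of
\(w\).  By \eqref{eq:Dzero}, the field \(D\) preserves the multiples of
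\(w\).  Applying \eqref{eq:relation} to a path from \(P\) to \(P'\), we
see that \(\Psi\) is a multiple of \(w\).

It remains to compute the leading coefficient.  The function
\[
  h=\sum_{i\geq1}c_{iN}\,\alpha_i/\omega_t
\]
is nonconstant on a general fiber, because the forms are independent.
For \(N=1\), the coefficient of \(\zeta\) is \(h+c_{01}\), which is
nonzero.  For \(N\geq2\), the coefficient of \(\zeta^N\) is
\(\partial_z^{N-1}h\).  This is also nonzero, since \(h\) has a pole and
\(\partial_z\) increases the order of every pole.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let \(S\) be a finite set of periodic points.  We regard the function
\(\Psi\) of Proposition~\ref{prop:psi} as a section of
\(\cL=\cO(-\Sigma)\), so that \(d=N\chi-n\).  The points of \(S\) are
solutions, and Proposition~\ref{prop:count} applies by
Lemma~\ref{lem:noinv}.

For \(k<N\), replacing \(k\) by \(k+1\) increases \((2k+1)d-k^2\chi\) by
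\[
  2d-(2k+1)\chi\geq\chi-2n=2g-2-n\geq0.
\]
The maximum is therefore attained at \(k=N\), and
\[
  |S|\leq N(N+1)\chi-(2N+1)n.
\]
The right-hand side increases with \(N\), and \(N\leq\rho+2\).  This
proves the stated bound.  Finally, \(\rho+2\leq2g-1\) and
\(\chi\leq4g-4\), so the bound is at most
\begin{equation}\label{eq:cubic}
  2g(2g-1)(4g-4)<16g^3.
\end{equation}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:veech}]
A nonarithmetic Veech surface is not a torus cover and has \(\rho=0\).
Theorem~\ref{thm:general} gives the bound
\(6(2g-2+n)-5n=12(g-1)+n\).

For the lower bound, take an unramified cover of degree \(g-1\) of the
surface obtained by gluing opposite sides of a regular decagon.  The
base is a nonarithmetic Veech surface of genus two \cite{Veech}.  Its
zeros are simple, so its six Weierstrass points are regular, and they
are periodic \cite{Moller}.  The cover has genus \(g\), and a
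finite-index subgroup of the affine group of the base lifts to it.  The
derivatives of the lifts form a lattice, so the lifts have finite index
in the affine group of the cover.  They permute the \(6(g-1)\) preimages
of the Weierstrass points, which are therefore periodic.
\end{proof}

\subsection{Two consequences}

Veech surfaces and their periodic points are defined in the same way
for quadratic differentials, using projective derivatives.

\begin{corollary}
A nonarithmetic Veech surface \((X,q)\) of genus \(g\), given by a
holomorphic quadratic differential, has at most \(28(g-1)\) periodic
points.
\end{corollary}

\begin{proof}
We may assume that \(q\) is not a square.  Let \((Y,\alpha)\) be its
orientation double cover.  It has at most \(4g-4\) branch points, so
\(g(Y)-1\leq4(g-1)\).  By \cite[Lemma~3.1]{SZ}, each affine automorphism
of \((X,q)\) lifts with the same projective derivative.  Hence
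\((Y,\alpha)\) is a nonarithmetic Veech surface, and the lifts have
finite index in its affine group.  Every periodic point of \(X\) thus
gives two periodic points of \(Y\), and Theorem~\ref{thm:veech} applies.
\end{proof}

Two points are \emph{finitely blocked} if some finite set of other
points meets every straight segment between them.  This includes the
case in which there is no such segment, that is, in which one point does
not illuminate the other.  Leli\`evre, Monteil and Weiss showed that a
given point fails to illuminate only finitely many others \cite{LMW}.

\begin{corollary}
On a translation surface of genus \(g\) that is not a torus cover, fewer
than \(16g^3\) points are finitely blocked from any given point.  On a
nonarithmetic Veech surface the number is at most \(18(g-1)\).
\end{corollary}

\begin{proof}
Apisa and Wright \cite[Section~3]{AW} construct a branched covering
\(X\to Q\), under which \(\omega^2\) is the pullback of a quadratic
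differential, with the following property.  Two finitely blocked points
either have the same image in \(Q\), or both belong to the set of zeros
and periodic points.

The covering factors through a translation surface of degree at most two
over \(Q\).  That surface is not a torus, so the Riemann--Hurwitz
formula bounds the degree of \(X\to Q\) by \(2g-2\).  The number in
question therefore exceeds the number of periodic points by at most
\(2g-2+n\leq4g-4\).  Adding \(4g-4\) to the left-hand side of
\eqref{eq:cubic} preserves that inequality, and adding it to the bound
of Theorem~\ref{thm:veech} gives \(18(g-1)\).
\end{proof}

\section{Torsion points}\label{sec:torsion}

We now take \(\Sigma=\varnothing\), so that \(\chi=2g-2\).  Throughout
this section, \(\cX\to\Delta\) is a family that is not trivial over any
subdisk, and \(S\) is a nonempty finite set of disjoint sections whose
differences are torsion on every fiber.  The flow of a holomorphic lift
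of \(\partial_t\) would trivialize the family.  Hence \(J\to\cX\) has no
holomorphic section, even after shrinking.

\subsection{Manin's equations}

Let \(\K\) be the field of meromorphic functions on \(\Delta\).  The
fiberwise holomorphic one-forms that depend meromorphically on \(t\)
form a \(g\)-dimensional subspace \(\Omega\) of
\(H^1(X_t;\C)\otimes\K\).  By the Leibniz rule,
\[
  \Omega^{(j)}=\Omega+\partial_t\Omega+\cdots+\partial_t^j\Omega
\]
is a \(\K\)-subspace, and \(\partial_t^j\) induces a \(\K\)-linear
surjection \(\Omega\to\Omega^{(j)}/\Omega^{(j-1)}\) for \(j\geq1\).  Let
\(\Omega_j\subseteq\Omega\) be its kernel.  Since the ambient space has
dimension \(2g\),
\begin{equation}\label{eq:codim}
  \sum_{j\geq1}\codim\Omega_j\leq g.
\end{equation}

Fix \(P\in S\), and write \(A_\beta=\int_P\beta\) for
\(\beta\in\Omega\).  For each \(y\in S\), the torsion condition gives a
rational homology class \(\gamma_y\) such that
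\(A_\beta(y)=\int_{\gamma_y}\beta\) for all \(\beta\).  By continuity,
\(\gamma_y\) is independent of \(t\).

If \(\beta\in\Omega_j\), there is a relation
\(\partial_t^j[\beta]=\sum_{i<j}\partial_t^i[\beta_i]\) with
\(\beta_i\in\Omega\).  We shrink so that these forms are holomorphic in
\(t\).  Every \(y\in S\) then satisfies
\begin{equation}\label{eq:manin}
  \frac{\dd^j}{\dd t^j}A_\beta(y)
  -\sum_{i<j}\frac{\dd^i}{\dd t^i}A_{\beta_i}(y)=0.
\end{equation}
For an arbitrary local section \(y\), the left-hand side is independent
of the path of integration, because the relation annihilates all
periods.

\subsection{The nondegenerate case}

\begin{proposition}\label{prop:nondeg}
If \(\Omega_1=0\), then \(|S|\leq22(g-1)\).
\end{proposition}

\begin{proof}
By \eqref{eq:codim}, we have \(\Omega_2=\Omega\).  The canonical system
has no base points, so after shrinking we can choose two forms
\(\alpha_1,\alpha_2\) without a common zero.  In a chart, write
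\(\alpha_i=f_i\,\dd x\).  Equation~\eqref{eq:manin} with \(j=2\) and
\(\beta=\alpha_i\) reads
\[
  f_i\,\dot v+q_i(v)=0,
\]
where \(q_i\) has holomorphic coefficients and degree at most two, and
its coefficient of \(v^2\) is \(\partial_xf_i\).  Eliminating \(\dot v\)
gives
\[
  \Psi=f_1q_2-f_2q_1,
\]
a section of the pullback of \(\cL=K\).  Its coefficient of \(v^2\) is
the Wronskian of \(f_1\) and \(f_2\), which is nonzero.  Thus \(N=2\)
and \(d=3\chi\).

Where \(f_i\neq0\), use the second-order field with \(a=-q_i/f_i\).  The
two fields differ by \((f_1f_2)^{-1}\Psi\,\partial_v\), and all members
of \(S\) are solutions.  If \(\Psi\) had an invariant monic factor, then
by Lemma~\ref{lem:nopole} its coefficients would be holomorphic after
shrinking.  The mean of its roots would be a holomorphic section of
\(J\), which does not exist.  Proposition~\ref{prop:count} now gives
\[
  |S|\leq\max(8\chi,11\chi)=22(g-1).\qedhere
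\]
\end{proof}

\subsection{The degenerate case}

\begin{proposition}\label{prop:deg}
If \(\Omega_1\neq0\), then \(|S|\leq8g-4\).
\end{proposition}

\begin{proof}
Choose a nonzero \(\alpha\in\Omega_1\), and write \(\alpha=f\,\dd x\)
locally.  Equation~\eqref{eq:manin} with \(j=1\) has the form
\(fv+f_0=0\), with \(f_0\) holomorphic.  It defines a meromorphic vector
field
\[
  V=\partial_t-(f_0/f)\,\partial_x
\]
on \(\cX\).  After shrinking, the polar divisor \(B\) of \(V\) is
supported on disjoint sections and satisfies
\(B\leq\operatorname{div}\alpha\).  It is nonzero because the family is
not trivial.  Let \(b\) be its degree on a fiber, so that
\(1\leq b\leq2g-2\).  At most \(2g-2\) members of \(S\) lie in
\(\operatorname{div}\alpha\), and the others are integral curves of
\(V\).

The divisor \(B\) is effective and special on each fiber.  By Clifford's
theorem, the forms \(\beta\) with \(\operatorname{div}\beta\geq B\) have
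codimension at least \(b/2\) in \(\Omega\).  By \eqref{eq:codim}, there
is a least \(N\geq1\) such that \(\Omega_N\) contains a form \(\beta\)
with \(\operatorname{div}\beta\not\geq B\), and
\begin{equation}\label{eq:clifford}
  (N-1)b\leq2g.
\end{equation}
Using the relation of order \(N\) for this form, define
\[
  \Phi=V^NA_\beta-\sum_{i<N}V^iA_{\beta_i}.
\]
This is a single-valued meromorphic function on \(\cX\), with poles only
on \(B\).  By \eqref{eq:manin}, it vanishes on the members of \(S\)
outside \(\operatorname{div}\alpha\).

Consider a component of \(B\) of multiplicity \(m\), and choose a chart
in which it is \(\{x=0\}\).  Applying \(V\) to a holomorphic function
gives a pole of order at most \(m\).  Applying it to a function that has
a pole raises the order by exactly \(m+1\).  Hence \(\Phi\) has a pole
of order at most
\[
  (N-1)(m+1)+m\leq(2N-1)m.
\]
On some component, \(\beta\) vanishes to an order \(\ell<m\).  There
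\(V^NA_\beta\) has a pole of order exactly \((N-1)(m+1)+m-\ell\), while
the other terms of \(\Phi\) have poles of order at most \((N-1)(m+1)\).
So \(\Phi\neq0\).

By \eqref{eq:clifford}, the number of zeros of \(\Phi\) on a general
fiber is at most
\[
  (2N-1)b\leq4g+b\leq6g-2.
\]
Therefore \(|S|\leq(6g-2)+(2g-2)=8g-4\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Let \(S\) be a nonempty finite subset of a torsion packet.  The curve,
these points and their torsion relations are defined over a finitely
generated extension of \(\overline\Q\).  They spread out to a smooth
family, with disjoint sections having torsion differences, over a smooth
irreducible variety defined over \(\overline\Q\).  Its map to the moduli
space of curves is nonconstant, since \(X\) cannot be defined over
\(\overline\Q\).  Restrict the family to a holomorphic disk on which
this map is nonconstant.  It is then not trivial over any subdisk, so
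Proposition~\ref{prop:nondeg} or Proposition~\ref{prop:deg} applies.
Since \(8g-4\leq22(g-1)\) for \(g\geq2\), we obtain
\(|S|\leq22(g-1)\).
\end{proof}

\end{document}
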